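# Finitely presented non-topologizable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinite finitely presented groups whose only Hausdorff group topology is the discrete one. We also determine the finitely generated subgroups of such groups: they are exactly the finitely generated groups with solvable word problem.

## 1. Introduction

A group is *non-topologizable* if it admits no non-discrete Hausdorff group topology. In 1946 Markov [Ma] asked whether an infinite group can have this property. He proved that a countable group $G$ is non-topologizable if and only if $G\setminus\{1\}$ is a finite union of solution sets of one-variable equations with coefficients in $G$. Banakh and Bardyla [BB] showed that, for countable groups, the analogous property for semigroup topologies is equivalent to injective categorical closedness.

The best previous existence results are the following.

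- Shelah [Sh], under CH, and Hesse [He] constructed uncountable examples.
- Olshanskii [Ol] found a countable example, a central extension of a free Burnside group.
- Klyachko and Trofimov [KT] constructed a finitely generated torsion-free example.
- Trofimov [Tr] embedded every countable group in a countable non-topologizable group.
- Klyachko, Olshanskii and Osin [KOO] constructed hereditarily non-topologizable Tarski monsters.

All these countable examples come from infinite presentations of Burnside type. To my knowledge, no infinite finitely presented example was known.

Fix the word
$$w(a,b)=\prod_{i=2}^{1000}ab\,(a^{-1}b)^i .$$

**Theorem A.** *Every finitely generated group $\Gamma$ with solvable word problem embeds in an infinite finitely presented group $G$ with the following property. There are $\alpha,y,y'\in G$ and a central involution $z$ such that, for $f(g)=w(g,\alpha g\alpha^{-1})$,*
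$$g\neq1\iff g=z\ \text{ or }\ f(g)=z\ \text{ or }\ f([g,y])=z\ \text{ or }\ f([g,y'])=z .$$

**Theorem B.** *Infinite finitely presented non-topologizable groups exist. A finitely generated group embeds in one if and only if it has solvable word problem.*

*Proof of B from A.* The four equations define closed sets in every Hausdorff group topology on $G$, so $\{1\}$ is open. Conversely, in a finitely presented non-topologizable group, Markov's criterion makes the nontrivial words recursively enumerable. So are the trivial words. Hence the word problem is solvable, and this passes to finitely generated subgroups. ∎

**Plan.** Section 2 constructs groups with an automorphism $\alpha$ in which $w(u,\alpha u)=z$ for every $u\notin\langle z\rangle$. The rest of the paper derives these infinitely many relations from finitely many. We encode them as values of a cocycle on a finitely generated subgroup of a self-embedded group $\Lambda$. The encoding must know which words $u$ are nontrivial in the group being constructed, and Kleene's recursion theorem arranges this.

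**Sources of ideas.** The central extension follows [Ol], and small cancellation over malnormal amalgams follows [Sh]. Section 5 uses Higman's rope trick [Hi]. Obtaining a finite presentation from an ascending HNN extension follows Olshanskii and Sapir [OS]. Automorphisms of the form $y\mapsto yv$ are used for embedding problems in [BFHZ]. Self-reference with length-decreasing recursive calls appears in the recent proof of the Boone–Higman conjecture [OAI]. We do not use that theorem. It does not yield ours, since finitely presented simple groups such as Thompson's $V$ are topologizable.

**Results used.** Besides normal forms and the recursion theorem, we use two results.

**(SC)** [LS, Theorems V.9.3 and V.11.2]. Let a symmetrized set of relators in a free product, possibly with amalgamation, satisfy $C'(\lambda)$ with $\lambda\le1/6$. Then every nontrivial element of its normal closure has a reduced form containing more than the fraction $1-3\lambda$ of a cyclically reduced relator. In particular, the factors embed in the quotient.

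**(H)** ([BORS]; see also [W, Theorem A]). A finitely generated group with solvable word problem embeds without distortion in a finitely presented group with solvable word problem.

## 2. A law with an automorphism

An *$\alpha$-group* is a group with a distinguished automorphism $\alpha$. Let $\mathfrak V$ be the variety of $\alpha$-groups satisfying $w(u,\alpha u)=1$. Let $E(X)$ be its free object on a countable set $X$.

The word $w$ has $501498$ letters $b$ and equally many letters $a^{\pm1}$. Denote its length by $n=1002996$. Both exponent sums are even. So $w(a,b)$ is unchanged when $a$ or $b$ is multiplied by a central involution, and every $\mathbb F_2[\alpha^{\pm1}]$-module belongs to $\mathfrak V$.

Let $\tilde E(X)$ be the $\alpha$-group generated by $X$ and an $\alpha$-fixed central element $z$, subject to $z^2=1$ and
$$w(u,\alpha u)=z\quad\text{for every word $u$ in the letters $\alpha^kx$ that is nontrivial in }E(X).$$

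**Proposition 2.1.** *In $\tilde E(X)$ we have $z\ne1$, and $\tilde E(X)/\langle z\rangle=E(X)$. The word problem of $E(\mathbb N)$ is solvable.*

The proposition and the presentation give a lifting principle.

**(L)** A map $X\to\tilde E(X')$ that induces an injective homomorphism $E(X)\to E(X')$ extends uniquely to an injective $\alpha$-homomorphism $\tilde E(X)\to\tilde E(X')$ fixing $z$.

### 2.1. One small cancellation step

Let $A,B$ be groups without involutions, and let $C$ be a common subgroup that is malnormal in both. Let $\Pi=A*_CB$ act on its Bass–Serre tree $\mathcal T$. A *turn* is an ordered pair of distinct edges with a common vertex. By malnormality, turns have trivial stabilizers. No element reverses a turn, since it would be an involution fixing a vertex.

Let $\mathcal P\subseteq(A\setminus C)\times(B\setminus C)$ be invariant under simultaneous conjugation by $C$. For $(a,b)\in\mathcal P$, write $w(a,b)=r_1\cdots r_n$ letter by letter and extend $(r_i)$ periodically. A *frame* is a sequence $(g_i)_{i\in\mathbb Z}$ in $\Pi$ with $g_{i-1}^{-1}g_i=r_i$.

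The edges $e_i=g_iC$ form a *relator line*. It has a direction, a numbering of its edges modulo $n$, and a *translation* $g_0w(a,b)g_0^{-1}$. Replacing $(g_i)$ by $(g_ic)$, with $c\in C$, gives another frame with the same data.

**Lemma 2.2.** *Two relator lines sharing $\ell=6010$ edges have the same direction and numbering. Up to a shift of indices by a multiple of $n$, their frames differ by right multiplication by one element of $C$.*

*Proof.* The turns corresponding to $a$ and $a^{-1}$ lie in different $\Pi$-orbits, since one is equivalent to the reverse of the other. So the common segment determines its sequence of exponents of $a$ up to a global sign.

This sequence has at least $3003$ terms. It therefore contains three plus signs, bounding two complete runs of minus signs. Plus signs are isolated and minus signs are not, which fixes the global sign. The lengths of the two runs are $(i,i+1)$ or $(1000,2)$. They fix the direction and the numbering.

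If $r_i=r_j=b$, then $g_jg_i^{-1}=g_{j-1}g_{i-1}^{-1}$ is the unique element taking $(e_{i-1},e_i)$ to $(e_{j-1},e_j)$. If $r_i=a$ and $r_j=a^{-1}$, then $g_jg_{i-1}^{-1}$ is the unique element taking $(e_{i-1},e_i)$ to $(e_j,e_{j-1})$. The first fact links interior indices of equal parity, and the second links the two parities. So the segment and one interior $g_i$ determine $(a,b)$ and the whole frame. ∎

Let $K$ be the normal closure in $\Pi$ of the elements $w(a,b)$, $(a,b)\in\mathcal P$. Weakly cyclically reduced conjugates of relators with a common prefix of $k$ syllables have axes sharing at least $k-1$ edges, in the same direction. Since $\ell+1<n/100$, Lemma 2.2 gives $C'(1/100)$.

Suppose also that $\tilde A,\tilde B$ are central extensions of $A,B$ by $\langle z\rangle\cong\mathbb Z/2$ that agree over $C$. A conjugate of $w(a,b)z$ in $\tilde A*_{\tilde C}\tilde B$ depends only on the frame and not on any lifts. So these relators also satisfy $C'(1/100)$, and $\tilde A,\tilde B$ embed in the corresponding quotient.

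By (SC), $\mathcal T$ covers the graph $\mathcal X=K\backslash\mathcal T$. A *relator arc* in $\mathcal X$ is the image of a segment of a relator line. We have two facts.

- By (SC), every non-backtracking closed path of positive length contains a relator arc of length $\lceil0.9n\rceil$.
- Relator arcs of length $n$ are closed. So a geodesic contains no relator arc longer than $n/2$.

**Lemma 2.3.** *In $\Pi/K$, the subgroups $A,B$ are malnormal, $A\cap B=C$, and there are no involutions.*

*Proof.* The graph $\mathcal X$ has no double edges, so $A\cap B=C$.

Suppose that $g\ne1$ fixes two distinct vertices of the same type. It fixes no turn. Hence a geodesic between these vertices has a subpath $P$ of length at least $2$ whose endpoints are its only fixed vertices. The closed path $P(gP)^{-1}$ does not backtrack. Its long relator arc contains terminal segments of both $P$ and $gP$ of length at least $0.4n$. Lifting to $\mathcal T$, we get two relator lines with a long overlap in opposite directions. This contradicts Lemma 2.2 and proves malnormality.

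An involution $g$ fixes no vertex. Choose a vertex $v$ of least displacement and a geodesic $P$ from $v$ to $gv$. By minimality, all subpaths of length $|P|\ge2$ of the closed path $P\cdot gP$ are geodesics. So this path contains a relator arc of length $\lceil 0.9n\rceil$, and $|P|\le n/2$. The arc then contains a subpath of length at least $0.4n$ together with its $g$-translate, which is shifted by $|P|$. Since $0<|P|<n$, this contradicts the uniqueness of the numbering. ∎

### 2.2. Construction of $\tilde E(X)$

We define groups $\tilde E_{[i,j]}$, generated by $z$ and the letters $\alpha^kx$ with $i\le k\le j$, and their quotients $E_{[i,j]}$ by $\langle z\rangle$. Shifted intervals give shifted copies. Start with $\tilde E_\varnothing=\langle z\rangle$ and $\tilde E_{[0,0]}=F(X)\times\langle z\rangle$.

For $m\ge0$ put
$$A=E_{[0,m]},\qquad B=E_{[1,m+1]},\qquad C=E_{[1,m]}.\tag{1}$$
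Let $\mathcal P$ consist of the $C$-conjugates of the pairs $(u,\alpha u)$ with $u\in A\setminus C$ and $\alpha u\notin C$. Define $\tilde E_{[0,m+1]}$ by imposing $w(a,b)=z$, $(a,b)\in\mathcal P$, on $\tilde A*_{\tilde C}\tilde B$. Lemma 2.3 supplies the hypotheses for the next step.

For every $1\ne u\in A$ we now have $w(u,\alpha u)=z$. Either this relation was just imposed, or $u$ lies in $E_{[1,m]}$ or $E_{[0,m-1]}$ and it holds by induction.

The union of the $E_{[i,j]}$ therefore satisfies the law, and it is defined by instances of the law. So it is $E(X)$. Likewise, the union of the $\tilde E_{[i,j]}$ is $\tilde E(X)$. The element $z$ survives every step.

### 2.3. The word problem

Let $X=\mathbb N$. Call a path in $\mathcal X$ *taut* if it does not backtrack and contains no relator arc longer than $0.6n$. We prove the following by induction, uniformly in $m$.

1. In $E_{[0,m]}$ the word problem is decidable. So is the relation $g'\in HgH$, for $H=E_{[0,m-1]}$ and for $H=E_{[1,m]}$.
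2. Let $m\ge1$. Given two vertices of the graph $\mathcal X$ of $E_{[0,m]}$ and a number $r$, one can compute a finite list of paths between them that includes all taut ones of length at most $r$.

Assertion 2 lets us decide equality and adjacency of vertices and find geodesics. The case $m=0$ is clear. Assume both assertions up to $m$, and use the notation (1).

**Step 1: given $\delta\in B$ and $1\le j\le m+1$, we can decide whether $\delta=\alpha(c)c^{-1}$ for some $c\in E_{[j,m]}$.**

Use downward induction on $j$. For $j=m+1$ the condition is $\delta=1$. For $j\le m$, it is necessary that $\delta=b_0a_0$ with $b_0\in E_{[j+1,m+1]}$ and $a_0\in E_{[j,m]}$. This is a membership test for $E_{[j,m+1]}$ followed by an adjacency test in its graph.

Any solution $c$ gives $c_1=a_0c=b_0^{-1}\alpha(c)$, which lies in the intersection $E_{[j+1,m]}$. The equation is thus equivalent to $\alpha(a_0)b_0=\alpha(c_1)c_1^{-1}$ with $c_1\in E_{[j+1,m]}$.

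**Step 2: membership in $\mathcal P$ is decidable.**

This is clear for $m=0$. Let $m\ge1$, $a\in A\setminus C$, $b\in B\setminus C$, and $a'=\alpha(a)\notin\alpha C$. Then $(a,b)\in\mathcal P$ exactly when $\delta b\delta^{-1}=a'$ for some $\delta=\alpha(c)c^{-1}$ with $c\in C$. By Step 1, it suffices to compute finitely many candidates for $\delta$.

The graph of $B$ has a base edge $e_0$ whose endpoints $o,o'$ have stabilizers $C,\alpha C$. Compute a geodesic $P$ from $o'$ to $a'o'$. For a solution $c$, put $e=ce_0$ and $e'=\alpha(c)e_0=\delta e$. Consider the path
$$e\cdot\delta^{-1}P\cdot(be)^{-1}$$
from $o$ to $bo$. If it does not backtrack, it is taut, and assertion 2 gives finitely many candidates for $e$. If it backtracks, then $e'$ is the first edge of $P$ or $a'e'$ is its last edge. This gives two candidates for $e'$.

Given $e$, choose $c_0\in C$ with $c_0e_0=e$. Then $\delta c_0$ lies in $\alpha C$ and conjugates $c_0^{-1}bc_0$ to $a'$. Given $e'$, choose $c_0'\in\alpha C$ with $c_0'e_0=e'$. Then $c_0'^{-1}\delta$ lies in $C$ and conjugates $b$ to $c_0'^{-1}a'c_0'$.

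In either case, malnormality shows that the corresponding double coset equation has at most one solution. Assertion 1 decides whether it exists, and a search then finds it.

**Step 3: relator lines are computable.**

By assertion 1, we can decide whether two turns of $\mathcal T$ are $\Pi$-equivalent and find the unique element relating them. Hence we can do the same for segments with at least two edges.

Given a segment of $\ell$ edges, try each direction and numbering. The proof of Lemma 2.2 computes the only candidate frame, up to $C$, and Step 2 lets us test it.

**Step 4: assertion 2 for $m+1$.**

Lift the given vertices to $o,v\in\mathcal T$. A *move* replaces $v$ by $\rho^{\pm1}v$, where $\rho$ is the translation of a relator line sharing at least $\ell$ edges with $[o,v]$. Each vertex has finitely many moves, and Step 3 computes them.

A taut path of length at most $r$ lifts to $[o,v']$ with $v'\in Kv$. If $v\ne v'$, then $[v,v']$ contains $\lceil0.9n\rceil$ edges of a relator line. At most $0.6n$ of them lie in $[o,v']$, so at least $0.3n$ lie in $[o,v]$. The corresponding move, in the appropriate direction, decreases $d(v,v')$. So $v'$ is reached from $v$ in at most $d(o,v)+r$ moves.

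**Step 5: assertion 1 for $m+1$.**

Let $o$ be the vertex of $\mathcal X$ fixed by $A$. Then $g'\in AgA$ exactly when some element of $A$ takes a chosen geodesic from $o$ to $go$ onto a geodesic from $o$ to $g'o$. Step 4 lists these geodesics, and Step 3 tests their lifts. The same argument applies to $B$.

In particular, membership in $A$ is decidable. If $g\in A$, enumerate consequences of the relations until $g$ is expressed in the generators of $A$, and use the word problem there.

This proves Proposition 2.1. ∎

The letters $A,B,C,n$ are now free for other uses. Put $L=1000$.

## 3. A finitely presented host

**Lemma 3.1.** *Let $(A_i)$ be a sequence of groups with specified finite generating sets and uniformly solvable word problems. There are a finitely presented group $M$ with solvable word problem and embeddings $A_i\to M$, computable from $i$, such that $|h|_M\ge L|h|_{A_i}$ for all $h\in A_i$.*

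*Proof.* Let $H_0$ be the direct sum of infinitely many copies of every $A_i$. List the generators of the copies as $h_1,h_2,\dots$, and set
$$U=\Big\langle H_0*\langle a\rangle*\langle b\rangle\ \Big|\ h_k=\prod_{j=1}^{100k}a^kb^j\quad(k\ge1)\Big\rangle .$$
Three consecutive full syllables determine the relator, its sign and the position. So pieces have at most four syllables, and $C'(1/30)$ holds. By (SC), $H_0$ embeds in $U=\langle a,b\rangle$, and Dehn's algorithm solves the word problem of $U$.

Suppose that $h\in H_0$ equals a word $v$ in $a,b$. Apply Dehn's algorithm to $vh^{-1}$, regarding each step as the insertion of a relator followed by reduction in the free product. A step using the $k$th relator inserts one letter $h_k^{\pm1}$. It lowers the number of $a$- and $b$-syllables by at least $160k-2\ge k$.

Eventually the syllable containing $h^{-1}$ becomes trivial. So $h$ is a product of letters $h_k^{\pm1}$ whose indices sum to at most $|v|$.

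By (H), $U$ embeds in a suitable $M$ with $|u|_U\le c_0|u|_M$ for a constant $c_0$. For each $i$, use a copy of $A_i$ whose generators all have index at least $Lc_0$. Projecting the above product onto this copy gives $Lc_0|h|_{A_i}\le|h|_U\le c_0|h|_M$. ∎

## 4. Encoding relations in an amalgam

Let $S$ be a finite alphabet containing $p,q$, and put $F=F(p,q)$. A *plain word* is a word in the formal letters $(\lambda y)^{\pm1}$, $\lambda\in F(S)$. Let $\Omega_e$ be the $e$th recursively enumerable set of plain words. Let
$$\Xi=\{1,\ y,\ y^{-1},\ \alpha y,\ (\alpha y)^{-1},\ z\}.$$
We write $\xi(v)$ for the result of substituting $v$ for $y$ in $\xi\in\Xi$. Each $\lambda$ will commute with $\alpha$. So for plain $u$, the word $R_u=w(u,\alpha u)z$ is a product of letters $\lambda\xi$.

From $e$ we compute a sequence $(\lambda_k,\xi_k)_{k\ge0}$ in $F(S)\times\Xi$ and a decidable set of *marked* indices, with these properties:

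- $|\lambda_k|\le k$, the index $0$ is marked, and $k,k+1$ are never both marked.
- For successive marks $k<l$, the block $\prod_{k\le i<l}\lambda_i\xi_i$, with its $1$'s deleted, is $R_u$ for some $u\in\Omega_e$. Every such $R_u$ occurs.

To do this, enumerate $\Omega_e$, and output $(1,1)$ while waiting for the next word or for $k$ to become large enough.

Let $\Lambda$ be any quotient of $F(S)$ for which killing $S\setminus\{p,q\}$ defines a retraction $\pi:\Lambda\to F$. Put $H=\Lambda*F(\tau_\xi:\xi\in\Xi)$, and extend $\pi$ by fixing the $\tau_\xi$. Define
$$\sigma_k=\lambda_k\,\pi(\lambda_k)^{-1}q^{2^k}p\,q^{2^k}\in\lambda_kF,\qquad \delta_k=\sigma_{k+1}^{-1}\sigma_k\tau_{\xi_k},$$
$$\Sigma=\langle\sigma_k\ (k\geq 0),\ \tau_\xi\ (\xi\in\Xi)\rangle,\qquad D=\langle\delta_k\ (k\ge0),\ \sigma_k\ (k\text{ marked})\rangle .$$

Give $\sigma_k$ weight $2^k$ and $\tau_\xi$ weight $1$. For $k\ne l$ we have $|2^k-2^l|\ge(2^k+2^l)/3$. So a reduced word $h$ in these letters, of total weight $\omega(h)$, satisfies
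$$|\pi(h)|\ge\tfrac23\,\omega(h).\tag{2}$$
Thus $\Sigma$ is free on these letters and $\pi$ is injective on it. Membership in $\pi(\Sigma)$ is decidable, and preimages are computable. Since $|\sigma_k|\le4\cdot2^k$, we also get
$$|h|_H\le6|\pi(h)|\qquad(h\in\Sigma).\tag{3}$$

Membership in $D$ is decidable within $\Sigma$. Take a graph with vertices $o,u_\xi,v_k$, where $v_k=o$ exactly for marked $k$, and with labelled edges
$$\tau_\xi:o\to u_\xi,\qquad\sigma_k:o\to v_k,\qquad\sigma_k:u_{\xi_k}\to v_{k+1}.$$
This graph is computable and folded. Its loops at $o$, read from right to left, form $D$.

Let $\hat H$ be a new copy of the free group $\pi(H)$. Define
$$\Delta(\Lambda)=H*_D\hat H,$$
identifying $D$ with the copy of $\pi(D)$. Let $J$ be the union of the standard generating sets of $H$ and $\hat H$. Note that $\Delta(\Lambda)$ is obtained from $\Delta(F(S))$ by imposing the relations of $\Lambda$. Put $B_1=\langle\tau_\xi\ (\xi\in\Xi),\hat H\rangle$.

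**Lemma 4.1.**

(a) *Uniformly in $S$ and $e$, the triviality of a $J$-word of length $m$ is decidable using the word problem of $\Lambda$ only on words of length at most $12m$.*

(b) *$|\lambda|_S\le6|\lambda|_J$ for $\lambda\in\Lambda$.*

(c) *$B_1=\Sigma*_D\hat H$. Each $b\in B_1$ has length at most $15|b|_J$ in the given generators of $B_1$.*

*Proof.* The map $\pi$ extends to $\Delta(\Lambda)$ by removing hats, and it does not increase length. By (3), a word of length $m$ that represents an element of $D$ can therefore be rewritten with length at most $m$ in $\hat H$, and at most $6m$ in $H$.

Cut a $J$-word into blocks from alternate factors. While there are several blocks and one lies in $D$, merge it with its neighbours. At every stage, a block is a subword of the input. It consists of letters of its own factor and of subwords representing elements of $D$. So an $H$-block of original length $m$ has a computable $H$-word of length at most $6m$.

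To test whether this block lies in $D$, find the only element of $\Sigma$ with the same $\pi$-image, if there is one. Test equality in $H$, using a word of length at most $12m$, and then use the folded graph. Blocks in $\hat H$ need no queries. The normal form theorem now gives (a) and (b).

We have $\sigma_0\in D$ and $\sigma_{k+1}=\sigma_k\tau_{\xi_k}\delta_k^{-1}$, with $|\pi(\delta_k)|\le6\cdot2^k+3$. By induction, $\sigma_k$ lies in $B_1$ and has $B_1$-length at most $10\cdot2^k$. So $B_1=\Sigma*_D\hat H$. By (2), each $h\in\Sigma$ has $B_1$-length at most $15|\pi(h)|$. The final $H$-blocks of a word representing an element of $B_1$ lie in $\Sigma$. This proves (c). ∎

## 5. A self-embedded group

By Lemma 4.1(a), the groups $\Delta(F(S))$, for all sizes of $S$ and all $e$, have uniformly solvable word problems. Apply Lemma 3.1 to them and to the given group $\Gamma$. This fixes $M\ge\Gamma$, with a finite generating set $S_M$. From now on,
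$$S=S_M\sqcup\{p,q,d\}.$$
The index $e$ remains arbitrary until Section 7, and all algorithms are uniform in $e$.

Let $A\le M$ be the copy of $\Delta(F(S))$ for this $S$ and $e$, with generators $a_j$, $j\in J$. We regard $J$ as disjoint from $S$, and write $s^\circ\in J$ for the copy of $s\in S$.

For $\Lambda$ as in Section 4, let $\psi:A\to\Delta=\Delta(\Lambda)$ be the natural surjection. Put
$$\Lambda^+=F*\big\langle M\times\Delta,\ d\ \big|\ dad^{-1}=a\psi(a)\ \ (a\in A)\big\rangle .\tag{4}$$
The second factor is an HNN extension.

In $\Lambda^+$, each $j\in J$ equals the $S$-word $\theta(j)=a_j^{-1}da_jd^{-1}$. Let $\mathcal R$ be the finite set consisting of the relators of $M$ and the commutators $[m,\theta(j)]$, for $m\in S_M$ and $j\in J$. These imply all relations of $A$ on the $\theta(j)$. Indeed, if $r(a_j)=1$, then
$$1=d\,r(a_j)\,d^{-1}=r(a_j)\,r(\theta(j))=r(\theta(j)).$$

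Define an endomorphism of $F(S)$ by $\varphi(s)=\theta(s^\circ)$. We have shown that if $\Lambda=\langle S\mid R\rangle$, then $\Lambda^+=\langle S\mid\mathcal R,\varphi(R)\rangle$. Now take
$$\Lambda=\langle S\mid\varphi^k(\mathcal R),\ k\ge0\rangle .$$
No relator involves $p$ or $q$, so the retraction $\pi$ exists. Moreover $\Lambda^+=\Lambda$.

Thus $\Lambda$ has the decomposition (4). It contains $M$ and $\Delta$, and $\varphi$ is an injective endomorphism onto the copy of $\Lambda$ inside $\Delta$. We henceforth regard $\Sigma,D,B_1$ as subgroups of $\Delta\le\Lambda$. In particular, $\sigma_k\in\varphi(\lambda_kF)$.

Put $B=F*B_1\le\Lambda$. Its generating set $S_B$ consists of $p,q$, the $\tau_\xi$ and the generators of $\hat H$. Let $\|\cdot\|$ be the weighted word length on $\Lambda$ in which letters of $S$ have weight $1$ and letters of $J$ have weight $L$.

**Lemma 5.1.**

(a) *$|\lambda|_S\le6\|\varphi(\lambda)\|/L$. Each $b\in B$ is an $S_B$-word of weight at most $15\|b\|$.*

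(b) *The word problem of $\Lambda$ and membership in $\varphi(\Lambda)$ and in $B$ are decidable.*

(c) *$B\cap dBd^{-1}=1$.*

*Proof.* Killing $F$, $d$ and $\Delta$ retracts $\Lambda$ onto $M$. So if a word of weight $m$ represents $a$ or $a\psi(a)$, with $a\in A$, then $|a|_A\le m/L$.

By Britton's lemma, a word of the HNN factor that represents an element of $M\times\Delta$ is a concatenation of base letters and such subwords. Its $\Delta$-component therefore has $J$-length at most its weight divided by $L$. Hence $L|g|_J\le\|g\|$ for $g\in\Delta$. Since $\|\cdot\|$ is additive over free product normal forms, Lemma 4.1 gives (a).

Given an $S$-word of length $m\ge1$, perform free product reduction and Britton reduction in (4). As just shown, each base segment can be stored as an $S_M$-word together with a $J$-word of length at most $m/L$.

To test for a pinch, first decide by bounded search whether the $M$-component is some $a\in A$. Then compare the $\Delta$-component with $1$ or $\psi(a)$. By Lemma 4.1(a), this calls the word problem of $\Lambda$ only on words of length at most $24m/L<m$. So the recursion terminates. The two membership problems are then decidable by the bounds in (a).

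For (c), Britton's lemma gives $\Delta\cap d\Delta d^{-1}=1$. If $b\in B\setminus B_1$, the free product normal form of $dbd^{-1}$ begins with a syllable in $dB_1$. Hence $dbd^{-1}\notin B$. ∎

## 6. An action on a free object

A *$\Lambda$-object* is a member of $\mathfrak V$ on which $\Lambda$ acts by automorphisms commuting with $\alpha$. It is *pointed* if it has a distinguished element fixed by $F$. In this section $z$ is read as $1$. For $s\in S_B$, put $\xi_s=\xi$ if $s=\tau_\xi$, and $\xi_s=1$ otherwise.

Choose computable left transversals $\mathcal C$ of $\varphi(\Lambda)$ and $\mathcal B$ of $B$, consisting of elements of least $\|\cdot\|$ in their cosets. Lemma 5.1(b) allows this.

### 6.1. The construction $T$

Let $(V,v)$ be a pointed $\Lambda$-object. Let $I$ be the coproduct in $\mathfrak V$ of copies $g\otimes V$, $g\in\mathcal C$. Let $\Lambda$ act by
$$h(g\otimes u)=g'\otimes\lambda u,\qquad\text{where }hg=g'\varphi(\lambda),\ g'\in\mathcal C.\tag{5}$$
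Write $\iota u=1\otimes u$. Thus $\varphi(\lambda)\iota=\iota\lambda$.

Put $n_k=\prod_{i<k}\lambda_i\xi_i(v)$. The law of $\mathfrak V$ gives
$$n_k=1\quad\text{for marked }k.\tag{6}$$

There is a cocycle $c:B\to I$, meaning $c(bb')=c(b)\cdot b\,c(b')$, with $c(s)=\xi_s(\iota v)$ for $s\in S_B$. To construct it, prescribe on the free group $\Sigma$
$$c(\tau_\xi)=\xi(\iota v),\qquad c(\sigma_k)=\iota n_k .$$
Since $\sigma_k\in\varphi(\lambda_kF)$ and $F$ fixes $v$,
$$c(\sigma_k\tau_{\xi_k})=\iota\big(n_k\cdot\lambda_k\xi_k(v)\big)=c(\sigma_{k+1}).$$
Together with (6), this shows that $c$ is trivial on $D$. Cocycles correspond to sections of semidirect products. So $c$ glues with the trivial cocycles on $\hat H$ and $F$ to give a cocycle on $B=F*(\Sigma*_D\hat H)$.

Let $T(V)$ be the coproduct of $I$ and the free object on symbols $[r]$, $r\in\mathcal B$. For $b\in B$ put $[rb]=[r]\cdot r\,c(b)$. Extend the action by
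$$h[r]=[hr].\tag{7}$$
The cocycle identity gives $h[g]=[hg]$ for all $g,h\in\Lambda$, so this is an action. We point $T(V)$ by $[1]$.

Cocycles that agree on generators are equal. Hence a $\Lambda$-homomorphism $T(V)\to V'$ is the same as the following data:

- an $\alpha$-homomorphism $\eta:V\to V'$ with $\eta\lambda=\varphi(\lambda)\eta$;
- an element $v'\in V'$ with $sv'=v'\,\xi_s(\eta v)$ for all $s\in S_B$.

### 6.2. Its fixed point

Let $Q$ be the $\Lambda$-object with generators $y=y_0,y_1,y_2,\dots$ and relations
$$\varphi^k(s)\,y_k=y_k\,\xi_s(y_{k+1})\qquad(s\in S_B,\ k\ge0).\tag{8}$$
The universal property above identifies $T(Q)$ with $Q$, with $[1]=y$ and $\iota y_k=y_{k+1}$. In particular, $\iota$ is an injective endomorphism of $Q$. Taking $s=\tau_y$ in (8) shows that $\Lambda y$ generates $Q$ as an $\alpha$-group.

**Proposition 6.1.** *$Q$ is the free object of $\mathfrak V$ on the family*
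$$X=\{g_1\iota\,g_2\iota\cdots g_k\iota\,(ry):k\ge0,\ g_i\in\mathcal C,\ r\in\mathcal B\}.$$
*Triviality of plain words in $Q$ is decidable, uniformly in $e$.*

*Proof.* Iterate $Q=T(Q)$ a total of $m$ times. This expresses $Q$ as the coproduct of copies of $Q$ and the free object on the members of $X$ with $k<m$. Factors of a coproduct are retracts, so $E(X)\to Q$ is injective.

We now rewrite $\lambda y$ effectively in terms of $X$, by recursion on $m=|\lambda|_S$. For $m=0$ we have $y\in X$. Otherwise write $\lambda=rb$ with $r\in\mathcal B$ and $b\in B$. Then $\|r\|\le m$ and $\|b\|\le2m$, so $b$ is an $S_B$-word of weight at most $30m$.

Apply (8) along this word. It expresses $\lambda y$ as $ry$ times a product of terms $(rb'\xi(\iota y))^{\pm1}$, where $b'$ is a prefix. Write $rb'=g\varphi(\lambda')$ with $g\in\mathcal C$. The term becomes $(g\iota\,\xi(\lambda'y))^{\pm1}$.

We have $\|g\|\le\|rb'\|\le31m$, so $\|\varphi(\lambda')\|\le62m$. By Lemma 5.1(a),
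$$|\lambda'|_S\le372m/1000<m .$$
Thus the recursion terminates, and $Q=E(X)$. Proposition 2.1 now gives decidability. ∎

## 7. Proof of Theorem A

By Proposition 6.1, an index for the set of plain words that are nontrivial in $Q$ can be computed from $e$. By the recursion theorem, we can fix $e$ such that
$$\Omega_e=\{u\text{ plain}:u\ne1\text{ in }Q\}.\tag{9}$$

Let $G$ have generators $S\cup\{t,\alpha,y,z\}$ and the following finitely many relations:

- $\mathcal R$, and $tst^{-1}=\varphi(s)$ for $s\in S$;
- $\alpha$ commutes with $S$ and $t$, the element $z$ is central, and $z^2=1$;
- $sys^{-1}=y\,\xi_s(tyt^{-1})$ for $s\in S_B$.

Here elements of $S_B$ are written as $S$-words, and operators act by conjugation: $g(h)=ghg^{-1}$.

Killing $y$ and $z$ retracts $G$ onto the direct product of $\langle\alpha\rangle$ and the ascending HNN extension of $\Lambda$ along $\varphi$. So $G$ is infinite and $\Gamma\le M\le\Lambda\le G$.

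**Lemma 7.1.** *$z\ne1$ in $G$.*

*Proof.* Let $P$ be the group generated by $\Lambda\times\langle\alpha\rangle$, elements $y_k$, and a central element $z$, subject to $z^2=1$ and the relations (8) with $z$ retained. It has an endomorphism $\Phi$ that extends $\varphi$, sends $y_k$ to $y_{k+1}$, and fixes $\alpha$ and $z$.

The group $G$ is the mapping torus of $\Phi$, so the kernel of $P\to G$ is $\bigcup_k\ker\Phi^k$. As $\Phi(z)=z$, it suffices to show that $z\ne1$ in $P$. Any derivation of $z=1$ uses only finitely many relations. So it suffices to satisfy (8) for $k<m$, with $z\neq1$, for every $m$.

We construct groups $V_m=\tilde E(X_m)$ with a $\Lambda$-action that commutes with $\alpha$ and fixes $z$. They will have $F$-fixed elements $v_m$ and pointed $\Lambda$-homomorphisms $V_m/\langle z\rangle\to Q$. Start with the permutation action on $X_0=\Lambda/F$, with $v_0$ the trivial coset.

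Given $V_m$, put $X_{m+1}=(\mathcal C\times X_m)\sqcup\mathcal B$. Then $E(X_{m+1})=T(V_m/\langle z\rangle)$, which maps to $T(Q)=Q$. We lift the construction of §6.1.

By (L), the maps $u\mapsto g\otimes u$ embed $V_m$ in $\tilde I=\tilde E(\mathcal C\times X_m)$, and formula (5) defines endomorphisms of $\tilde I$. They form an action, as one checks on generators.

If $u\in\Omega_e$, then $u\ne1$ in $Q$ by (9). So $u(v_m)\notin\langle z\rangle$, and $R_u(v_m)=1$ in $V_m$. Thus (6) holds in $V_m$ with $z$ retained. The same argument as before gives a cocycle $B\to\tilde I$.

By (L) again, formula (7) extends the action to $V_{m+1}$. Put $v_{m+1}=[1]$.

In $V_m\rtimes(\Lambda\times\langle\alpha\rangle)$, the elements $y_k=\iota^kv_{m-k}$, $k\le m$, satisfy (8) for $k<m$. Here $z\ne1$ by Proposition 2.1. ∎

**Lemma 7.2.** *$f(u)=z$ in $G$ for every $u\in\Omega_e$.*

*Proof.* The cocycle $c(b)=y^{-1}b(y)$ on $B$ is trivial on $\hat H$, and hence on $D$. Therefore
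$$c(\sigma_{k+1})=c(\sigma_k\tau_{\xi_k})=c(\sigma_k)\cdot t\big(\lambda_k\xi_k(y)\big).$$
Also $c(\sigma_k)=1$ for marked $k$. So every block $R_u$ is trivial in $G$. ∎

Let $N_0\le G$ be generated by $z$ and all $\alpha^j\lambda(y)$, $j\in\mathbb Z$, $\lambda\in\Lambda$. The relations give
$$t(y)=y^{-1}\tau_y(y),\qquad t\alpha(y)=y^{-1}\tau_{\alpha y}(y).\tag{10}$$
Hence $t(N_0)\le N_0$, and $N=\bigcup_{k\ge0}t^{-k}(N_0)$ is normal in $G$.

The group $G$ maps to the ascending HNN extension of $Q\rtimes(\Lambda\times\langle\alpha\rangle)$ along the injective endomorphism given by $\iota$ and $\varphi$. This gives a homomorphism $\kappa:N_0\to Q$ that kills $z$, commutes with $\Lambda$ and $\alpha$, and carries $t$ to $\iota$.

**Lemma 7.3.** *$f(g)=z$ for every $g\in N\setminus\langle z\rangle$.*

*Proof.* The equation $f(g)=z$ is invariant under conjugation of $g$ by $t$ or $\alpha$, and under multiplication of $g$ by $z$. So we may assume that $g\in N_0$.

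Suppose first that $\kappa(g)\ne1$. Conjugate by a power of $\alpha$ so that $g$ is a word in $z$ and letters $\alpha^j\lambda(y)$ with $j\ge0$. By (10), conjugation by $t$ lowers each positive $j$ by one and takes plain words to plain words. We may therefore assume that $g$ is a plain word. It remains nontrivial in $Q$, because $\iota$ is injective. Now (9) and Lemma 7.2 give $f(g)=z$.

It remains to show that $\ker\kappa=\langle z\rangle$. Lift $X$ to $N_0$ by replacing $\iota$ with $t$. By the previous paragraph, these lifts satisfy all defining relations of $\tilde E(X)$. So they define a homomorphism $\tilde E(X)\to N_0$.

The rewriting in Proposition 6.1 uses only the relations of $\Lambda$, the relations (8), and the commutation rules for $\iota$ and $\alpha$. It is therefore valid in $G/\langle z\rangle$, and our homomorphism is onto. Its composite with $\kappa$ is the natural map $\tilde E(X)\to E(X)=Q$, whose kernel is $\langle z\rangle$. ∎

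Put $y'=d(y)$.

**Lemma 7.4.** *If $[g,y]$ and $[g,y']$ lie in $\langle z\rangle$, then $g\in N$.*

*Proof.* Write $g=t^{-a}u\lambda\alpha^jt^b$, with $a,b\ge0$, $u\in N_0$ and $\lambda\in\Lambda$. Let $\bar Q$ be the largest elementary abelian $2$-quotient of $Q$. Applying $\kappa$ gives
$$\lambda\alpha^j\iota^b(v)=\iota^a(v)\quad\text{in }\bar Q,\qquad v\in\{y,y'\}.\tag{11}$$

Since $\mathfrak V$ contains all $\mathbb F_2[\alpha^{\pm1}]$-modules, $\bar Q$ is the free module on $X$. So $\iota$ is injective on it, and the sum $\bar I=\bigoplus_{h\in\mathcal C}h\iota\bar Q$ is direct. The quotient $\bar Q/\bar I$ is the permutation module $\mathbb F_2[\alpha^{\pm1}][\Lambda/B]$. In it, $y$ and $y'$ map to the basis elements $B$ and $dB$.

If $a,b\ge1$, then (11) gives $\lambda\iota\bar Q\cap\iota\bar Q\ne0$. So $\lambda=\varphi(\lambda')$ for some $\lambda'$. Replace $(a,b,\lambda)$ by $(a-1,b-1,\lambda')$. This preserves both (11) and the element $t^{-a}\lambda\alpha^jt^b$.

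We may thus assume that $\min(a,b)=0$. Reading (11) in $\bar Q/\bar I$ now gives $a=b=0$, $j=0$ and $\lambda\in B\cap dBd^{-1}$. By Lemma 5.1(c), $\lambda=1$. Hence $g\in N$. ∎

We can now finish the proof. Let $g\ne1$.

- If $g\in N$, then $g=z$ or $f(g)=z$, by Lemma 7.3.
- If $g\notin N$, then one of $[g,y]$, $[g,y']$ lies in $N\setminus\langle z\rangle$, by Lemma 7.4. So $f$ takes the value $z$ on it.

Finally, $g=1$ satisfies none of the four equations, since $f(1)=1\ne z$ by Lemma 7.1. This proves Theorem A. ∎

## 8. Categorical closedness

Discrete subgroups of Hausdorff topological groups are closed. So $G$ is closed in every Hausdorff topological group that contains it as an abstract subgroup.

The situation for semigroups is different. Banakh and Bardyla [BB] prove that a countable group whose $T_1$ semigroup topologies are all discrete is closed in every $T_1$ topological semigroup containing it. They also prove that a countable discrete group is closed in all zero-dimensional topological semigroups containing it if and only if it is polybounded, and that polyboundedness passes to quotients.

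Our group $G$ maps onto $\mathbb Z$, which is not polybounded. Hence $G$ is a non-closed discrete subgroup of a zero-dimensional topological semigroup. So the hypothesis on semigroup topologies in [BB] cannot be weakened to non-topologizability, even for finitely presented groups.

We do not know whether there is an infinite finitely presented group all of whose $T_1$ semigroup topologies are discrete.
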